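\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\ra}{\rightarrow}
\newcommand{\La}{{\textstyle\bigwedge^2}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ob}{\operatorname{ob}}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[prop]{Question}

\title[Rational Gushel--Mukai fourfolds]{Gushel--Mukai fourfolds of discriminants $26$ and $34$ are rational}
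\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Which Gushel--Mukai fourfolds are rational? These are the smooth complex Fano fourfolds of Picard number one, index two and degree ten. The general one is the intersection of $\Gr(2,5)\subset\bP^9$ with a hyperplane and a quadric. They have $24$ moduli. Debarre, Iliev and Manivel \cite{DIM} showed that those with extra Hodge classes form countably many divisors, indexed by a discriminant $d$, and that there is an associated K3 surface of degree $d$ when
$$d=10,\ 20,\ 26,\ 34,\ 50,\ 52,\ 58,\ \ldots$$

The very general Gushel--Mukai fourfold is irrational \cite{BMP}. So is the very general one of discriminant $d$ whenever $d$ is not a sum of two squares \cite{Fay}. An associated K3 surface has been expected to give rationality \cite{HS}, but by the recent preprint \cite{OAI} the analogous prediction for cubic fourfolds fails in large discriminant. Rationality is known for $d=10$, by work of Roth \cite{Roth} and \cite[\S 7]{DIM}, and for $d=20$, by work of Hoff and Staglian\`o \cite{HS}. Computer searches by Staglian\`o \cite{Sta1,Sta2,Sta3} have produced many special surfaces and further rational examples, some of discriminant $26$. To our knowledge, $10$ and $20$ are the only discriminants that have been settled completely.

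We settle the next two cases: \emph{every Gushel--Mukai fourfold of discriminant $26$ or $34$ is rational} (Theorem~\ref{theo:main}). These account for four irreducible divisors in the period space. We also show that rational fourfolds are dense in the divisors of discriminants $16$ and $18$, where the associated K3 surfaces are twisted (Theorem~\ref{theo:twisted}).

\

Section~\ref{sect:RC} parametrizes the fourfolds containing certain rational surfaces of degrees eight and nine. It uses the congruences of secant curves introduced by Russo and Staglian\`o \cite{RS}; trisecant conics were applied to Gushel--Mukai fourfolds in \cite{HS}. Section~\ref{sect:HT} states the main theorem and gives a criterion for a family of high codimension to dominate a divisor of periods. Such domination was observed for fourfolds containing planes in \cite[\S 7]{DIM}; the criterion is our main new ingredient. We verify it by hand in Section~\ref{sect:CB}. Section~\ref{sect:dP} treats discriminants $16$ and $18$.

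The argument for $d=34$ runs as follows. We embed an octic del Pezzo surface $S$ in $\Gr(2,5)$ so that sections of the universal rank-two bundle vanish at three points of $S$ (\S\ref{subsect:8}). Each triple lies on a conic, which meets a fourfold $X\supset S$ in one residual point. This point determines the triple (\S\ref{subsect:res}), so $X$ is birational to $\bP^4$ (\S\ref{subsect:RP}). Such $X$ have codimension five in moduli. However, the period map has four-dimensional fibers, and fourfolds in the same fiber are birational (\S\ref{subsect:SoR}). It is therefore enough to prove that $S$ is obstructed in every direction along the fiber. The obstruction does not involve the quadric defining $X$ (\S\ref{subsect:crit}), and it can be read off from a few polynomials in one variable (\S\ref{subsect:34}).

\section{Rationality construction}\label{sect:RC}

All varieties are defined over the complex numbers.

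\subsection{Surfaces in the Grassmannian}
Let $V$ be a vector space with basis $s_0,\ldots,s_4$. Let $G\subset\bP^9$ be the Grassmannian of its two-dimensional quotients, with tautological sequence
$$0\ra\cK\ra V\otimes\cO_G\ra\cE\ra0.$$
Put $h=c_1(\cE)$ and $\sigma=c_2(\cE)$. The linear forms on $\bP^9$ are the elements of $\La V$, which has basis $p_{ij}=s_i\wedge s_j$. We specify a map to $G$ by writing each $s_i$ as a pair of functions on an open set; the $p_{ij}$ then pull back to the $2\times2$ minors.

If $\omega\in\La V$ has rank four then $Y=G\cap\{\omega=0\}$ is a smooth fivefold with $K_Y=-4h$. Its smooth quadric sections $X$ are Gushel--Mukai fourfolds, with $K_X=-2h$ and $c_2(X)=3h^2+\sigma$.

Let $S$ be a del Pezzo surface with $K_S^2\ge5$, so that $H^1(T_S)=0$. Call an embedding $S\subset G$ \emph{suitable} if
\begin{itemize}
\item $-K_S\cdot h\ge4$;
\item $\La V\ra H^0(\cO_S(1))$ is onto, and its kernel contains a form of rank four;
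\item $H^1(T_G|_S)=H^2(T_G|_S)=0$.
\end{itemize}
By Kodaira vanishing, $H^1(\cO_S(n))=0$ for all $n$ and $H^2(\cO_S(n))=0$ for $n\ge0$. A hyperplane section of genus $g$ has degree at least $2g+2$. Hence $S$ is projectively normal and cut out by quadrics \cite[ch.~8]{Eis}.

Suitable embeddings form a smooth open subset of the space of morphisms $S\ra G$. Let $\cF_S$ be the space of triples $(\iota,\omega,q)$, where $\iota$ lies in the same component of this subset as the given embedding, $\omega\in\La V$ has rank four, $q\in H^0(\cO_G(2))$, and
$$X=G\cap\{\omega=q=0\}$$
is a smooth fourfold containing $\iota(S)$.

\begin{prop}\label{prop:family}
The space $\cF_S$ is smooth and irreducible. Given $\iota$, and $\omega$ of rank four vanishing on $\iota(S)$, it contains $(\iota,\omega,q)$ for general $q$ vanishing on $\iota(S)$. At each point of $\cF_S$ we have $H^2(N_{S/X})=0$, and the image of the Kodaira--Spencer map is the kernel of the natural map
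$$\ob:H^1(T_X)\ra H^1(N_{S/X}).$$
\end{prop}
\begin{proof}
By projective normality, $\cF_S$ is open in a vector bundle over the space of embeddings. The rank-three bundle $N^{\vee}_{S/Y}(2)$ is generated by the quadrics through $S$, so a general quadric gives a nowhere vanishing section. Thus $X$ is smooth along $S$, and it is smooth elsewhere by Bertini's theorem.

Since $H^1(T_S)=0$, the map $H^0(T_G|_S)\ra H^0(N_{S/G})$ is onto. Consider
$$0\ra N_{S/X}\ra N_{S/G}\ra\cO_S(1)\oplus\cO_S(2)\ra0.$$
A first-order variation of $(\omega,q)$ lifts to $\cF_S$ exactly when its restriction to $S$ comes from $H^0(N_{S/G})$, that is, when its class in $H^1(T_X)$ is killed by $\ob$. These variations span $H^1(T_X)$, because the Koszul complex and Bott's theorem give $H^1(T_G|_X)=0$. Finally, $H^2(N_{S/G})=0$, so the sequence gives $H^2(N_{S/X})=0$.
\end{proof}

\begin{lemm}\label{lemm:vanish}
Let $S\subset G$ be a del Pezzo surface. Suppose that the zero scheme $Z\subset S$ of some $s\in V$ consists of linearly independent reduced points, and that $H^0(\cI_Z(h+K_S))=0$. Then $T_G|_S$ has no higher cohomology.
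\end{lemm}
\begin{proof}
Write $E=\cE|_S$. The sequence $0\ra\cO_S\ra E\ra\cI_Z(1)\ra0$ shows that $E$ has no higher cohomology and that $H^2(E^{\vee})=H^0(E(K_S))^{\vee}=0$. Tensoring it with $E^{\vee}\simeq E(-1)$ gives $H^2(E^{\vee}\otimes E)=0$. Now use
$0\ra E^{\vee}\otimes E\ra V^{\vee}\otimes E\ra T_G|_S\ra0$.
\end{proof}

\subsection{Residual points on conics}\label{subsect:res}
Let $S\subset G$ be suitable, and fix finitely many decompositions $h=A_j+B_j$ in $\Pic(S)$. A set $Z\subset S$ of three distinct points is a \emph{good triple} if
\begin{enumerate}
\item[(i)] some nonzero $s\in V$ vanishes on $Z$;
\item[(ii)] no line through two points of $Z$ lies in $G$;
\item[(iii)] $Z$ imposes independent conditions on each $|A_j|$ and each $|B_j|$, and the members of the series $|B_j|$ through $Z$ together cut out $Z$ as a scheme.
\end{enumerate}
Conditions (ii) and (iii) are open. By (ii), any two points of $Z$ give subspaces of $V^{\vee}$ that span a hyperplane. Hence $Z$ determines $s$ up to scalar.

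\begin{prop}\label{prop:residual}
A good triple $Z$ spans a plane, which meets $G$ in a smooth conic $C$. A general quadric through $S$ meets $C$ in $Z$ and one further point. No other good triple has a conic passing through a given point of $C\setminus Z$.
\end{prop}
\begin{proof}
The zero locus of $s$ in $G$ is a quadric $\Gr(2,4)=G\cap\bP^5$ containing $Z$. By (ii), $Z$ spans a plane, and this plane meets the quadric in a conic containing no side of the triangle $Z$. Such a conic is smooth.

We use catalecticants, in the manner of Sylvester. A point $p$ in the span of $S$ is a functional on $H^0(\cO_S(1))$, so multiplication of sections gives maps
$$c_j(p):H^0(B_j)\ra H^0(A_j)^{\vee}.$$
They have rank at most one if $p\in S$, and at most two if $p$ is on a tangent line to $S$. Suppose that $p$ lies in the plane of $Z$ but on no side of the triangle. Then $p$ is a combination of the three evaluations with nonzero coefficients. By (iii), $c_j(p)$ has rank three and kernel $H^0(\cI_Z(B_j))$, and these kernels determine $Z$.

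This applies to every point of $C\setminus Z$, which proves the last assertion and shows that $C\setminus Z$ misses $S$. It also applies to a general point on the tangent line to $C$ at a point of $Z$, so this line is not tangent to $S$. Thus $C\cap S=Z$ as schemes. The quadrics through $S$ therefore generate $\cO_C(2h-Z)$, a line bundle of degree one.
\end{proof}

See \cite{CR} for the general theory of varieties with a unique secant space through a general point.

\subsection{An octic del Pezzo surface}\label{subsect:8}
Let $S_8$ be the blowup of $\bP^2$ at the origin of the affine $(x,y)$-plane, with line class $\ell$ and exceptional curve $e$. Put
$$s_0=(1,0),\quad s_1=(0,x),\quad s_2=(x,2y),\quad s_3=(x^2+y,xy),\quad s_4=(xy,y^2).$$
The minors are
\begin{gather*}
p_{01}=x,\quad p_{02}=2y,\quad p_{03}=xy,\quad p_{04}=y^2,\quad p_{12}=-x^2,\quad p_{13}=-x^3-xy,\\
p_{14}=-x^2y,\quad p_{23}=-x^2y-2y^2,\quad p_{24}=-xy^2,\quad p_{34}=y^3.
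\end{gather*}
They span the cubics through the origin, so they embed $S_8$ in $G$ with $h=-K_{S_8}$. Their one linear relation is the rank-four form
$$\omega=p_{23}-p_{14}+2p_{04}=s_2\wedge s_3+(2s_0-s_1)\wedge s_4.$$
We use the single decomposition $A=\ell$, $B=2\ell-e$.

\begin{prop}\label{prop:8}
The embedding $S_8\subset G$ is suitable. The zero scheme of $s=s_0+s_1+s_4$ is a good triple; in particular $\sigma\cdot S_8=3$.
\end{prop}
\begin{proof}
We have
$$s\wedge s_0=-x-y^2,\quad s\wedge s_2=2y-x^2+xy^2,\quad s\wedge s_3=-x^3-y^3.$$
The linear terms show that $s$ has no zero on $e$, and the cubic terms show that it has none at infinity. In the affine plane $s=(1+xy,x+y^2)$ has three simple zeros $(-y^2,y)$, where $y^3=1$. Together with the origin they are four distinct points of a smooth conic, which gives (iii).

At these points
$$(p_{01},p_{02},p_{03},p_{12},p_{13},p_{23})=(-y^2,\,2y,\,-1,\,-y,\,2,\,-3y^2).$$
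The polar form of the Pl\"ucker quadric $p_{01}p_{23}-p_{02}p_{13}+p_{03}p_{12}$ takes the value $6y^2y'^2-3(y+y')=9y''$ on two of them, where $y''$ is the remaining cube root of unity. This gives (ii). Lemma~\ref{lemm:vanish} applies because $h+K_{S_8}=0$.
\end{proof}

\subsection{A conic bundle of degree nine}\label{subsect:9}
Let $t$ be an affine coordinate on $\bP^1$ and put
$$S_9=\{x^2+txy+y^2=z^2\}\subset\bP^1\times\bP^2.$$
This is the blowup of $\bP^2$ at the four base points $o_1,\ldots,o_4$ of a pencil of conics, no three of them collinear. The singular conics occur at $t=\pm2,\infty$. Let $f$ be the class of a fiber over $\bP^1$ and $\ell$ the line class, so that $K_{S_9}=-f-\ell$. On the chart $z=1$ put
$$s_0=(1,0),\quad s_1=(t,1),\quad s_2=(0,t),\quad s_3=(y+2tx,tx),\quad s_4=(ty-x,ty).$$
The minors extend to sections of $2f+\ell$:
\begin{gather*}
p_{01}=z,\quad p_{02}=p_{34}=tz,\quad p_{12}=t^2z,\quad p_{03}=tx,\quad p_{04}=ty,\\
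p_{13}=(t^2-2t)x-y,\quad p_{14}=(t^2-t)y+x,\\
p_{23}=-ty-2t^2x,\quad p_{24}=tx-t^2y.
\end{gather*}
They span all nine sections, so they embed $S_9$ in $G$ with $h=2f+\ell$. Their one linear relation is $\omega=p_{34}-p_{02}$.

For $j=1,2$, let $|A_j|$ be the series of conics through the base points other than $o_j$. Let $|B_j|$ be the series of cubics through all four base points and singular at $o_j$. Then $A_j+B_j=h$ and $B_1\cdot B_2=3$.

\begin{prop}\label{prop:9}
The embedding $S_9\subset G$ is suitable. The section $s_1$ has four simple zeros, any three of which form a good triple; in particular $\sigma\cdot S_9=4$.
\end{prop}
\begin{proof}
The zero scheme of $s_1$ is given by $z=p_{13}=p_{14}=0$. It is empty over $t=\infty$, and otherwise these equations reduce to
$$z=0,\qquad y=(t^2-2t)x,\qquad \Delta(t):=t^4-3t^3+2t^2+1=0,$$
which imply the equation of $S_9$. The polynomial $\Delta$ is irreducible modulo $2$, hence over $\bQ$. So there are four simple zeros, lying on distinct smooth conics of the pencil.

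At these points $p_{02}=p_{34}=0$ and
\begin{equation}\label{eqn:four}
(p_{03},p_{04},p_{23},p_{24})=t\,(x,\,y,\,-t^2x,\,-t^2y).
\end{equation}
The polar form of $p_{02}p_{34}-p_{03}p_{24}+p_{04}p_{23}$ takes the value
$$tt'(t'^2-t^2)(xy'-x'y)$$
on two of them. Here $t'\ne-t$, since $\Delta(t)-\Delta(-t)=-6t^3$. Also $xy'\ne x'y$, since each point of the line $z=0$ lies on just one conic of the pencil. This proves (ii).

Let $Z$ consist of three of the zeros. No member of $|A_j|$ or $|B_j|$ contains the line $z=0$, as no three base points are collinear. So these series restrict isomorphically to the complete series of degrees two and three on the line. Thus $Z$ imposes independent conditions on both, and it lies on a unique cubic $\Gamma_j$ of $|B_j|$.

If $\Gamma_j$ were reducible, it would be the union of a line and a conic, both through $o_j$. If the conic belongs to the pencil, then each of the two contains at most one point of $Z$. Otherwise the line joins two base points, so it lies in a singular conic of the pencil and misses $Z$, while the conic contains at most two points of $Z$. Both cases are impossible. Hence $\Gamma_1$ and $\Gamma_2$ are irreducible, and they are distinct because their singular points differ. As $B_1\cdot B_2=3$, they cut out $Z$ on $S_9$. This proves (iii).

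The entries of (\ref{eqn:four}) are proportional to $1$, $t^2-2t$, $-t^2$, $-t^2(t^2-2t)$, which are linearly independent modulo $\Delta$. So the four zeros are linearly independent. They lie on no member of $|h+K_{S_9}|=|f|$, and Lemma~\ref{lemm:vanish} applies.
\end{proof}

\subsection{Rationality proof}\label{subsect:RP}
\begin{theo}\label{theo:rat}
For $S=S_8$ or $S_9$, the general fourfold $X$ in the family $\cF_S$ is rational.
\end{theo}
\begin{proof}
For $S_8$, let $T=\bP^4$ be the space of nonzero $s\in V$ up to scalar, and assign to $s$ its zero scheme $Z\subset S$. For $S_9$, let $T$ be the $\bP^2$-bundle over $S$ of pairs $(w,[s])$ with $s(w)=0$, and assign to a pair the set $Z$ of remaining zeros of $s$. In both cases $T$ is a rational fourfold.

We impose three conditions: the zeros of $s$ are finite and simple; $Z$ is good; and $\{q=0\}$ meets the conic $C$ in $Z$ and one further point. These conditions are open on the total space of the fourfolds $T$ over $\cF_S$. By Propositions~\ref{prop:residual}, \ref{prop:8} and \ref{prop:9}, they hold somewhere. So for a general point of $\cF_S$ they hold on a dense open subset $T^{\circ}\subset T$.

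The conic $C$ lies in $Y$, because $\omega$ vanishes on $Z$. Hence the residual point defines a morphism $T^{\circ}\ra X$. This point determines $Z$ by Proposition~\ref{prop:residual}, and $Z$ determines $[s]$ and $w$. The morphism is therefore injective. It is birational because $X$ is irreducible of dimension four.
\end{proof}

\section{Hodge theory and period partners}\label{sect:HT}

\subsection{Statement of results}\label{subsect:SoR}
A Gushel--Mukai fourfold is either a quadric section of a fivefold $Y$ as above or a double cover of a four-dimensional linear section of $G$. We allow both kinds. It has \emph{discriminant} $d$ if $h^2$ and $\sigma$ lie in a saturated rank-three lattice of Hodge classes with determinant $d$. Write $\wp$ for the period map, with values in a quasi-projective variety $\cD$ of dimension $20$, and $\cD_d\subset\cD$ for the divisor of discriminant $d$. We need three facts.
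\begin{enumerate}
\item[(P1)] Deformations are unobstructed and the local period map is a submersion \cite[\S4, Th.~4.4]{DIM}.
\item[(P2)] The divisor $\cD_d$ is irreducible if $4\mid d$. If $d\equiv2\pmod8$, it has two components, exchanged by a natural involution $r$ of $\cD$ \cite[Cor.~6.3]{DIM}.
\item[(P3)] If $\wp(X')$ equals $\wp(X)$ or $r(\wp(X))$, then $X$ and $X'$ are birational.
\end{enumerate}
The last fact combines the following results. Each $X$ has an associated Lagrangian subspace, which determines and is determined by $\wp(X)$ \cite[Th.~5.1, Rem.~5.28]{DK2}. The involution $r$ corresponds to duality of Lagrangians \cite{OG}. Fourfolds with isomorphic or dual Lagrangians are birational \cite[Cor.~4.16, Th.~4.20]{DK1}.

\begin{theo}\label{theo:main}
Every smooth Gushel--Mukai fourfold of discriminant $26$ or $34$ is rational.
\end{theo}

Together with the known cases $d=10,20$, this gives:
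\begin{coro}
A Gushel--Mukai fourfold with an associated K3 surface of degree less than $50$, in the sense of \cite[\S6]{DIM}, is rational.
\end{coro}

For a smooth rational surface $S\subset X$, the normal bundle sequence and Riemann--Roch give
\begin{align*}
S\cdot S&=(3h^2+\sigma)\cdot S+2h\cdot K_S+2K_S^2-12,\\
\chi(N_{S/X})&=2+2h^2\cdot S+h\cdot K_S-S\cdot S.
\end{align*}
For our two surfaces we obtain
$$
\begin{array}{c|ccc}
 &h^2&\sigma&S_8\\ \hline
h^2&10&4&8\\ \sigma&4&2&3\\ S_8&8&3&15
\end{array}
\qquad\qquad
\begin{array}{c|ccc}
 &h^2&\sigma&S_9\\ \hline
h^2&10&4&9\\ \sigma&4&2&4\\ S_9&9&4&15
\end{array}
$$
and
\begin{equation}\label{eqn:chi}
\chi(N_{S_8/X})=-5,\qquad\chi(N_{S_9/X})=-2.
\end{equation}
The determinants are $34$ and $26$. They are squarefree, so both lattices are saturated.

\begin{prop}\label{prop:dominant}
The periods of $\cF_{S_8}$ are dense in a component of $\cD_{34}$. The periods of $\cF_{S_9}$ are dense in a component of $\cD_{26}$.
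\end{prop}

\begin{proof}[Proof of Theorem~\ref{theo:main}, assuming Proposition~\ref{prop:dominant}]
Let $d=26$ or $34$. The period map is algebraic. By Theorem~\ref{theo:rat}, (P2) and (P3), there is a dense Zariski open set $U\subset\cD_d$ such that every fourfold with period in $U$ is rational.

Put any $X$ of discriminant $d$ in a locally complete algebraic family. By (P1), $X$ lies in the closure of $\wp^{-1}(U)$. Rationality specializes in smooth projective families \cite{KT}, so $X$ is rational.
\end{proof}

We prove Proposition~\ref{prop:dominant} in \S\ref{subsect:crit} and Section~\ref{sect:CB}.

\subsection{A criterion for dominance}\label{subsect:crit}
Each $\mu\in V$ defines a symmetric bilinear form $P_{\mu}$ on $\La V$ by
$$\mu\wedge\eta\wedge\eta'=P_{\mu}(\eta,\eta')\,s_0\wedge\cdots\wedge s_4.$$
Let $M$ be the kernel of $\La V\otimes\cO_G\ra\cO_G(1)$. For a smooth surface $S\subset G$, let $M_S\subset M|_S$ be the rank-seven bundle of linear forms vanishing on the embedded tangent planes of $S$. Both bundles contain $\La\cK$, and
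$$M/\La\cK=\Omega^1_G(1),\qquad M_S/\La\cK=N^{\vee}_{S/G}(1).$$
A \emph{$\mu$-form} on $M$ or $M_S$ is an $\cO$-valued bilinear form $B$ with
\begin{equation}\label{eqn:form}
B(\eta,\eta')+B(\eta',\eta)=P_{\mu}(\eta,\eta'),\qquad B(\eta,k)=0\quad\text{for }k\in\La\cK.
\end{equation}
In particular, a $0$-form is an alternating form on the quotient by $\La\cK$.

\begin{prop}\label{prop:criterion}
Let $S\subset G$ be suitable and let $\omega$ be a rank-four form vanishing on $S$. Put
\begin{align*}
V_{\omega}&=\{\mu\in V:P_{\mu}(\omega,\omega)=0\},\\
V_S&=\{\mu\in V_{\omega}:M_S\text{ has a global $\mu$-form}\}.
\end{align*}
Let $X\subset Y$ be a smooth quadric section containing $S$. Assume that
\begin{enumerate}
\item[(a)] the only global $0$-form $B$ on $M_S$ with $B(\,\cdot\,,\omega)=0$ is zero;
\item[(b)] $\dim V_S\le5+\chi(N_{S/X})$.
\end{enumerate}
Then the image of $\cF_S$ in $\cD$ has dimension at least $19$.
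\end{prop}
\begin{proof}
The space $V_{\omega}$ has dimension four. We map it to the kernel of $d\wp$ and compute the obstruction to deforming $S$ in the resulting directions.

\emph{Step 1: classes on $G$ and $Y$.} The form $P_{\mu}$ vanishes on $\La\cK$, because $\cK$ has rank three. Given a local splitting $M=\La\cK\oplus M'$, the formula
$$B(k+m,k'+m')=P_{\mu}(k,m')+\tfrac12P_{\mu}(m,m')$$
therefore defines a $\mu$-form. Choose such forms $B_i$ on an open cover of $G$. The differences $B_i-B_j$ define a class
$$\kappa_{\mu}\in H^1(G,(\La T_G)(-2)),$$
which is linear in $\mu$. Its image in $H^1(S,(\La N_{S/G})(-2))$ is the obstruction to the existence of a global $\mu$-form on $M_S$.

Contraction with $\omega$ gives an exact sequence
$$0\ra(\La T_Y)(-2)\ra(\La T_G)(-2)|_Y\ra T_Y(-1)\ra0.$$
For $\mu\in V_{\omega}$, the functional $B_i(\omega,\cdot\,)$ kills both $\La\cK$ and $\omega$, so it is a local section of $T_Y(-1)$. Hence the contraction of $\kappa_{\mu}|_Y$ is a coboundary. We may thus lift $\kappa_{\mu}|_Y$, linearly in $\mu\in V_{\omega}$, to
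$$\kappa'_{\mu}\in H^1(Y,(\La T_Y)(-2)).$$

\emph{Step 2: deformations of $X$.} The sequence $0\ra T_X\ra T_Y|_X\ra\cO_X(2)\ra0$ does not split, since $H^0(T_{\bP^9}(-2)|_X)=0$ by the Euler sequence. Its class $\epsilon$ therefore spans the one-dimensional space $H^1(T_X(-2))=H^1(\Omega^3_X)$. Taking exterior squares gives
$$0\ra\Omega^2_X\ra(\La T_Y)(-2)|_X\ra T_X\ra0.$$
Up to sign, the connecting map $H^1(T_X)\ra H^2(\Omega^2_X)$ is contraction with $\epsilon$. By Griffiths' formula this is the differential $d\wp$ of the local period map. So the image $v_{\mu}\in H^1(T_X)$ of $\kappa'_{\mu}$ lies in $\ker d\wp$.

\emph{Step 3: obstructions.} By adjunction, $(\La N_{S/X})(-2)=\cO_S(K_S)$. The last sequence, restricted to $S$, thus maps onto
$$0\ra\cO_S(K_S)\ra(\La N_{S/Y})(-2)\ra N_{S/X}\ra0.$$
Here $H^1(\cO_S(K_S))=0$, which has two consequences. First, (a) says that the middle term has no sections, so $H^0(N_{S/X})=0$. By Proposition~\ref{prop:family}, we get $h^1(N_{S/X})=-\chi(N_{S/X})$. Second, if $\ob(v_{\mu})=0$ then $\kappa'_{\mu}$ maps to zero in $H^1((\La N_{S/Y})(-2))$. In that case $\kappa_{\mu}$ maps to zero in $H^1((\La N_{S/G})(-2))$, so $\mu\in V_S$. Using (b), we find
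$$\dim\ob(\ker d\wp)\ge4-\dim V_S\ge h^1(N_{S/X})-1.$$
Hence $\ker\ob+\ker d\wp$ has codimension at most one in $H^1(T_X)$. Since $d\wp$ has rank $20$, its restriction to $\ker\ob$ has rank at least $19$. Proposition~\ref{prop:family} completes the proof.
\end{proof}

\section{Computations on conic bundles}\label{sect:CB}

\subsection{Hyperplanes tangent along a conic}
Both $S_8$ and $S_9$ are conic bundles $t:S\ra\bP^1$, where $t=y/x$ on $S_8$. Let $f$ be the fiber class. Adding twice a variable fiber to a fixed member of $|h-2f|$ gives a hyperplane section singular along that fiber. Its equation lifts to a quadratic polynomial $\eta(t)$ with coefficients in $\La V$. Regarding $t$ as a function on $S$, we obtain a section $\eta$ of $M_S(2f)$.

Let $B$ be a global $\mu$-form on $M_S$ and let $\eta,\eta'$ be two such sections. Then $B(\omega,\eta)$ and $B(\eta,\omega)$ are sections of $\cO_S(2f)$, and $B(\eta,\eta')$ is a section of $\cO_S(4f)$. In other words, they are \emph{polynomials in $t$ alone}, of degrees at most $2$, $2$ and $4$.

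We also need coordinates on $M/\La\cK$. Write $\eta=\sum_{i<j}a_{ij}p_{ij}$ and $a_{ji}=-a_{ij}$. Evaluating the $s_j$ in $\cE$, put
$$\psi_i(\eta)=\sum_ja_{ij}s_j\in\cE.$$
Where $p_{01}\ne0$, the map $\psi=(\psi_2,\psi_3,\psi_4)$ identifies $M/\La\cK=\cK\otimes\cE$ with $\cE^{\oplus3}$.

\subsection{Discriminant $26$}
\begin{prop}\label{prop:26}
The surface $S_9$ satisfies condition \textup{(a)}, and $\dim V_{S_9}\le3$.
\end{prop}
\begin{proof}
The sections $x,y,z$ of $h-2f$ give
\begin{align*}
\eta_x&=-\tfrac12(p_{23}+p_{04})-2tp_{03}+t^2(p_{14}+p_{24}+p_{04}-p_{03}),\\
\eta_y&=p_{03}-p_{24}-2tp_{04}-t^2\bigl(p_{13}+2p_{03}+\tfrac12(p_{23}+p_{04})\bigr),\\
\eta_z&=p_{12}-2tp_{02}+t^2p_{01}=(s_1-2ts_0)\wedge(s_2-t^2s_0).
\end{align*}
Let $B$ be a global $\mu$-form. By the table of minors, both factors of $\eta_z$ vanish at the four points of $S_9$ given by
$$z=0,\qquad y=-(t^2+2t)x,\qquad\Delta(-t)=0.$$
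At these points $\eta_z\in\La\cK$. Therefore
\begin{equation}\label{eqn:div}
B(\omega,\eta_z)=0,\quad\text{and $\Delta(-t)$ divides $B(\eta_x,\eta_z)$ and $B(\eta_y,\eta_z)$}.
\end{equation}

On the conic $t=0$, $x^2+y^2=1$, the bundle $\cK$ has basis $s_2$, $k_3=s_3-ys_0$, $k_4=s_4+xs_0$. There
$$\omega+2y\eta_x-x\eta_y=k_3\wedge k_4-y\,s_2\wedge k_3+x\,s_2\wedge k_4\in\La\cK.$$
The functions $1,x,y$ are independent on the conic, so
\begin{equation}\label{eqn:zero}
B(\eta_z,\omega)=B(\eta_z,\eta_x)=B(\eta_z,\eta_y)=0\quad\text{at }t=0.
\end{equation}
By (\ref{eqn:div}) and (\ref{eqn:zero}), $P_{\mu}(\omega,p_{12})=0$. But $s_0\in V_{\omega}$ and $P_{s_0}(\omega,p_{12})=1$. Hence $\dim V_{S_9}\le3$.

For (a), consider the determinant $\delta$ of $\omega,\eta_x,\eta_y,\eta_z$ in $N^{\vee}_{S/G}(1)$. This bundle has first Chern class $-h-K_S=-f$, so $\delta$ is a section of $\cO_S(5f)$. At the point $t=\infty$, $x=y=0$ we have $\La\cK=\langle p_{03},p_{04},p_{34}\rangle$. Modulo this space, the four sections take the independent values
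$$-p_{02},\qquad p_{14}+p_{24},\qquad -p_{13}-\tfrac12p_{23},\qquad p_{01}.$$
So $\delta\ne0$. By the relations found above, $\delta$ vanishes on the five fibers $t\Delta(-t)=0$.

Now let $B$ be alternating, with $\omega$ in its kernel. The polynomials $B(\eta_x,\eta_z)$ and $B(\eta_y,\eta_z)$ have five zeros by (\ref{eqn:div}) and (\ref{eqn:zero}), so they vanish. Thus $\eta_z$ is also in the kernel of $B$. On the chart $z=1$, $t\neq\infty$, the vectors $\psi_2(\omega)=(1,0)$ and $\psi_2(\eta_z)=(t,-1)$ are independent. There $B$ descends to the rank-two bundle $N^{\vee}_{S/G}(1)/\langle\omega,\eta_z\rangle$, and so $B(\eta_x,\eta_y)$ is a multiple of $\delta$. This polynomial also has five zeros and vanishes. Hence $B=0$.
\end{proof}

\subsection{Discriminant $34$}\label{subsect:34}
\begin{prop}\label{prop:34}
Let $\mu\in V_{\omega}$ and let $B$ be a global $\mu$-form on $M_{S_8}$. Then $\mu=0$ and $B=0$.
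\end{prop}
\begin{proof}
Put $\eta_0=\omega$. The products of $(y-tx)^2$ with $1,x,y$ lift to
\begin{align*}
\eta_1&=p_{04}-2tp_{03}-t^2p_{12},\\
\eta_2&=-p_{24}+2tp_{14}-t^2(p_{13}+p_{03}),\\
\eta_3&=p_{34}+2tp_{24}-t^2p_{14}.
\end{align*}
Write $b_{ij}(t)=B(\eta_i,\eta_j)$ and
$$\mu=m_1(2s_0-s_1)+m_2s_2+m_3s_3+m_4s_4.$$
The first condition in (\ref{eqn:form}) gives $b_{00}=0$ and
\begin{equation}\label{eqn:sym}
\begin{aligned}
b_{01}+b_{10}&=m_1-2m_2t+2m_3t^2,& b_{11}&=m_3t^2+2m_4t^3,\\
b_{02}+b_{20}&=4m_1t-3m_2t^2,& b_{22}&=-3m_1t^2+2m_2t^3,\\
b_{12}+b_{21}&=-2m_1t+3m_2t^2+m_4t^4.
\end{aligned}
\end{equation}

\emph{The fiber $t=\infty$.} This is the line $x=0$. The leading coefficients of $\eta_1$ and $\eta_3$ are $-p_{12}$ and $-p_{14}$. For every $y\ne0$ we have
$$2p_{14}-yp_{12}=s_1\wedge(2s_4-ys_2)\in\La\cK$$
at the point $(0,y)$. So the top coefficients of $b_{i1}$ and $b_{i3}$ vanish:
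\begin{equation}\label{eqn:deg}
\deg b_{01},\ \deg b_{03}\le1,\qquad\deg b_{i1},\ \deg b_{i3}\le3\quad(i\ge1).
\end{equation}

\emph{The fiber $t=0$.} Use coordinates $(x,t)$ with $x\ne0$ and $y=tx$. The values of $\psi$ are
$$
\begin{array}{c|ccc}
 &\psi_2&\psi_3&\psi_4\\ \hline
\eta_0&(x^2+tx,\,tx^2)&(-x,\,-2tx)&(-2,\,x)\\
\eta_1&(0,\,t^2x)&(2t,\,0)&(-1,\,0)\\
\eta_2&(-tx^2,\,-t^2x^2)&(t^2,\,t^2x)&(x,\,0)\\
\eta_3&(2t^2x^2,\,2t^3x^2)&(tx^2,\,t^2x^2)&(-x^2-3tx,\,-tx^2-3t^2x)\\ \hline
\zeta&(0,\,-6t^4x^2)&(3t^4,\,3t^4x)&(0,\,0)
\end{array}
$$
where
$$\zeta=tx(x+3t)\eta_0+tx(x-3t)\eta_1+(x^2+6tx+3t^2)\eta_2+x\eta_3.$$
The rows $\eta_0,\eta_1,\eta_2,\zeta$ are independent for $t\ne0$, so the $\eta_i$ generically span $M_S/\La\cK$. The last row shows that
\begin{equation}\label{eqn:zeta}
\zeta\equiv t^4\zeta'\pmod{\La\cK}
\end{equation}
for a local section $\zeta'$ of $M_S$. Hence $t^4$ divides
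$$B(\eta_i,\zeta)=x^2(tb_{i0}+tb_{i1}+b_{i2})+x(3t^2b_{i0}-3t^2b_{i1}+6tb_{i2}+b_{i3})+3t^2b_{i2},$$
and so it divides the coefficient of each power of $x$.

Take $i=0$. The coefficients of $x^0$ and $x^2$ give $b_{02}=ct^2$ and $b_{01}=-ct$ for a constant $c$. The coefficient of $x$ is then $9ct^3+b_{03}$. By (\ref{eqn:deg}), $c=0$, and all the $b_{0j}$ vanish.

Now (\ref{eqn:sym}) determines $b_{10}$ and $b_{20}$. Take $i=1$. The coefficient of $x^2$ gives
$$b_{12}\equiv-m_1t+2m_2t^2-3m_3t^3\pmod{t^4},$$
and the coefficient of $x^0$ gives $m_1=0$. Since $\deg b_{21}\le3$, we obtain
$$b_{12}=2m_2t^2-3m_3t^3+m_4t^4,\qquad b_{21}=m_2t^2+3m_3t^3.$$
By (\ref{eqn:deg}), $b_{13}$ and $b_{23}$ have no term in $t^4$. Therefore, modulo $t^5$,
$$B(\eta_1,\zeta)\equiv t^4(3m_4x^2-15m_3x+6m_2),\qquad B(\eta_2,\zeta)\equiv3m_3x^2t^4.$$
Put $\theta=\eta_2+x\eta_1$. By (\ref{eqn:zeta}),
\begin{equation}\label{eqn:first}
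B(\theta,\zeta')|_{t=0}=3m_4x^3-12m_3x^2+6m_2x.
\end{equation}

\emph{A second evaluation.} Along $t=0$, the bundle $\cK$ has basis $k_2=s_2-xs_0$, $k_3=s_3-x^2s_0$, $k_4=s_4$. There $\theta=-k_2\wedge k_4$, and the table gives
$$\zeta'\equiv-6x\,k_2\wedge s_1+3k_3\wedge(s_0+s_1)\pmod{\La\cK}.$$
Also $\mu\equiv(m_2x+m_3x^2)s_0$ modulo $\cK$. Since $\theta\in\La\cK$ along this fiber, (\ref{eqn:form}) yields
$$B(\theta,\zeta')|_{t=0}=P_{\mu}(\theta,\zeta')|_{t=0}=-3(m_2x+m_3x^2).$$
Comparing with (\ref{eqn:first}), we find
$$3m_4x^3-9m_3x^2+9m_2x=0$$
for all $x\ne0$. Hence $\mu=0$.

It follows that $b_{ij}=0$ for $i,j\le2$. For $i=1,2$, the coefficient of $x$ in $B(\eta_i,\zeta)$ is now $b_{i3}$, which vanishes by (\ref{eqn:deg}). As $B$ is alternating, all the $b_{ij}$ vanish, and $B=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dominant}]
By (\ref{eqn:chi}) and Propositions~\ref{prop:26} and \ref{prop:34}, both surfaces satisfy the hypotheses of Proposition~\ref{prop:criterion}. Their families have irreducible period images of dimension at least $19$, contained in the divisors $\cD_{26}$ and $\cD_{34}$.
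\end{proof}

This completes the proof of Theorem~\ref{theo:main}.

\section{Sextic del Pezzo fibrations}\label{sect:dP}

Fibrations in sextic del Pezzo surfaces give dense sets of rational cubic fourfolds in discriminants $18$ \cite{AHTV} and $24$ \cite{Has}. Proposition~\ref{prop:criterion} lets us apply this technique to smooth Gushel--Mukai fourfolds. For a density result on nodal ones, see \cite{GRZ}.

\begin{theo}\label{theo:twisted}
Let $d=16$ or $18$. A general Gushel--Mukai fourfold of discriminant $d$ is birational to a fibration in sextic del Pezzo surfaces over $\bP^2$. Among the fourfolds of discriminant $d$ there is a countable union of loci, of codimension two in moduli, that parametrizes rational fourfolds and is dense in the Euclidean topology.
\end{theo}

\subsection{Two quartic surfaces}
Each surface $S$ below spans a $\bP^5$. Let $L\subset\La V$ be the four-dimensional space of linear forms vanishing on it. Any global $\mu$-form $B$ is constant on $L\times L$. So if $l\in L$ lies in $\La\cK$ at a single point of $S$, then $B(L,l)=0$.

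\subsubsection*{The Veronese surface}
Take $S=\bP^2$ with line class $\ell$, take $\cE|_S=\cO(\ell)^{\oplus2}$, and put
$$s_0=(x,0),\quad s_1=(y,x),\quad s_2=(0,y),\quad s_3=(z,0),\quad s_4=(0,z).$$
Then $L=\langle p_{03},\,p_{04}+p_{13},\,p_{14}+p_{23},\,p_{24}\rangle$, and we choose $\omega=p_{03}+p_{24}$. The embedding is suitable, by the last sequence in the proof of Lemma~\ref{lemm:vanish}. We find $\sigma\cdot S=1$, $S\cdot S=7$ and $\chi(N_{S/X})=-3$. The lattice $\langle h^2,\sigma,S\rangle$ has determinant $18$.

The form $(s_0+cs_1+c^2s_2)\wedge(s_3+cs_4)$ lies in $\La\cK$ at the point $x+cy=z=0$, and these forms span $L$ as $c$ varies. So $\mu\in V_S$ forces $P_{\mu}|_L=0$, which gives $\mu\in\langle s_3,s_4\rangle$. This is (b). For (a), note that
$$(\La N_{S/Y})(-2)=N^{\vee}_{S/Y}(\ell)\subset\Omega^1_Y|_S(\ell).$$
The last bundle is the quotient of $\Omega^1_G|_S(\ell)=\cK|_S^{\oplus2}$ by $\cO(-\ell)$, so it has no sections.

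On the span of $S$, the Pl\"ucker quadrics restrict to five of the six minors of the symmetric $3\times3$ matrix defining $S$. They are thus linearly independent.

\subsubsection*{The quartic scroll}
Take $S=\bP^1\times\bP^1$ with affine coordinates $(u,t)$, and put
$$s_0=(u,0),\quad s_1=(1,0),\quad s_2=(0,1),\quad s_3=(0,t),\quad s_4=(ut,t^2).$$
Then $L=\langle p_{01}\rangle\oplus L'$ with $L'=\langle p_{23},\,p_{24}+p_{03},\,p_{34}+p_{04}\rangle$, and we choose $\omega=p_{01}+p_{23}$. The bundle $\cE|_S$ is an extension of $\cO(0,2)$ by $\cO(1,0)$, so the embedding is again suitable. We find $\sigma\cdot S=2$, $S\cdot S=6$ and $\chi(N_{S/X})=-2$. The lattice has determinant $16$.

The form $(s_0+s_3-cs_2)\wedge(s_4-cs_3)$ lies in $\La\cK$ at $(u,t)=(0,c)$, and these forms span $L'$. So $B(L,L')=0$ for every global $\mu$-form $B$. Since $s_1\in V_{\omega}$ and $P_{s_1}|_{L'}\ne0$, condition (b) holds.

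If $B$ is alternating, it therefore vanishes on $L\times L$. Let $e_i$ be the basis dual to $s_i$, fix $t$, and put $v=e_2+te_3+t^2e_4$. The vectors
$$v\wedge e_3,\qquad v\wedge e_4,\qquad e_1\wedge(e_0+te_4)$$
are tangent to the cone over $G$ along the whole line $R\subset S$ on which $t$ takes this value. They are independent as functionals on $L$. Hence they span a trivial subbundle of $N_{S/G}(-1)|_R$, with quotient a line bundle of degree $(h+K_S)\cdot R=-1$. It follows that the sections of $(\La N_{S/G})(-2)|_R$ inject into $\La L^{\vee}$. Thus $B=0$, which is (a).

In the coordinates $u_i=p_{0,i+2}$ and $v_i=p_{1,i+2}$ on the span of $S$, the Pl\"ucker quadrics are the three minors $u_iv_j-u_jv_i$, together with $u_1^2-u_0u_2$ and $u_1v_1-u_2v_0$. They too are linearly independent.

\subsection{Proof of Theorem~\ref{theo:twisted}}
Smooth Gushel--Mukai fourfolds of discriminant less than $10$ do not exist \cite[\S4.5]{Deb}, so both lattices $\Lambda=\langle h^2,\sigma,S\rangle$ are saturated. By Proposition~\ref{prop:criterion}, $\cF_S$ dominates a component of $\cD_d$. In view of (P1)--(P3), it suffices to work in a dense open subset of $\cF_S$.

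In its span, $S$ is cut out by a six-dimensional space of quadrics. The Pl\"ucker quadrics and a general $q$ span this space, so $X\cap\bP^5=S$ as schemes. Projection from $\bP^5$ thus defines a morphism
$$\Bl_S(X)\ra\bP^2.$$
It is onto, because the fiber class pushes forward to $h^2-S\neq0$. A general fiber $W$ is smooth and embeds in $X$ with class $h^2-S$. It has degree six, and $-K_W=h|_W$ by adjunction. If $W$ were disconnected, it would contain a cubic surface. Since $X$ is cut out by quadrics, it would then contain a $\bP^3$, contradicting $\Pic(X)=\bZ h$. So $W$ is a sextic del Pezzo surface.

A sextic del Pezzo surface with a zero-cycle of degree one is rational over its ground field \cite[Prop.~8]{AHTV}. The integral Hodge conjecture holds for $H^4(X,\bZ)$ \cite{Perry}. Hence $X$ is rational as soon as it has an integral Hodge class $\gamma$ with $\gamma\cdot W=1$.

The class $W$ is primitive in the unimodular lattice $H^4(X,\bZ)$, so there is an integral class $\gamma_0$ with $\gamma_0\cdot W=1$. Every $\gamma\in\gamma_0+\Lambda^{\perp}$ has the same property. The orthogonal projections of these classes are dense in the real projective space $\bP(\Lambda^{\perp}\otimes\bR)$. Each period in $\cD_d$ is orthogonal to a nonzero vector of $\Lambda^{\perp}\otimes\bR$, so the divisors in $\cD_d$ on which some $\gamma$ is a Hodge class have dense union. Over the image of our open subset of $\cF_S$, these divisors give the required loci. \qed

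\begin{ques}
Is the general Gushel--Mukai fourfold of discriminant $50$, $52$ or $58$ rational? By (P3), it would be enough to find a family of rational examples whose periods have dimension $19$.
\end{ques}

\end{document}
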